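# On the discontinuity of spectra for families of periodic magnetic operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** On $\mathbb R^n$ the spectrum of a magnetic Hamiltonian varies continuously with the field. We show that this principle fails for periodic operators on general configuration spaces. On the universal cover of a suitable closed four-manifold, the ground state energy of the magnetic Laplacian is discontinuous on a set of field strengths of positive measure. On a suitable finitely presented group, the spectrum of a Harper-type operator is discontinuous at almost every flux, so reduced twisted group $C^*$-algebras need not form a continuous field. Finally, for one fixed operator, the periodic functions with values in $[0,1]$ that occur as the upper spectral edge are exactly the lower semicontinuous ones.

## 1. Introduction and main results

Continuity of the spectrum with respect to the magnetic field is classical for Harper's operator [El] and for Schrödinger operators [AS, Ne1]. Athmouni, Măntoiu and Purice [AMP] extended it to elliptic magnetic pseudodifferential operators on $\mathbb R^n$. They also gave it an abstract explanation: the resolvents are sections of a continuous field of twisted crossed products in the sense of Rieffel [Ri].

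Half of that argument needs only strong continuity. The other half, the stability of gaps, rests on the amenability of $\mathbb R^n$. The method has been extended to amenable groupoids [BBD], and amenability can be replaced by exactness (combine [KW] with [PR]) or by rapid decay [St]. To our knowledge it was not known whether any such hypothesis is needed when the space and the symbol are fixed and only a periodic field varies. We show that one is needed, and we determine what remains true without it.

Let $\Gamma$ be a finitely generated group. A *vector potential* is an antisymmetric function $a:\Gamma\times\Gamma\to\mathbb R$. It has *periodic field* if its flux
$$b(x,y,w):=a(x,y)+a(y,w)+a(w,x)$$
is invariant under left translations. For $h=h^*$ in the group ring $\mathbb C\Gamma$ we consider the self-adjoint operator on $\ell^2(\Gamma)$
$$[H^a\psi](x):=\sum_{y\in\Gamma}e^{ia(x,y)}\,h(x^{-1}y)\,\psi(y).\tag{1.1}$$
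It belongs to the reduced group $C^*$-algebra twisted by the cocycle $(k,l)\mapsto e^{ib(1,k,kl)}$. For $\Gamma=\mathbb Z^2$ this class contains Harper's operator.

**Definition 1.1** ([Be, AMP]). A family of closed sets $\sigma_t\subset\mathbb R$ is *outer continuous* at $t_0$ if every compact set disjoint from $\sigma_{t_0}$ is disjoint from $\sigma_t$ for $t$ near $t_0$. It is *inner continuous* at $t_0$ if every open set meeting $\sigma_{t_0}$ meets $\sigma_t$ for $t$ near $t_0$.

The map $t\mapsto H^{a_0+ta_1}$ is strongly continuous. Its spectra are therefore always inner continuous, and their maximum is lower semicontinuous.

**Theorem 1.2.** *For every $\nu\ge4$ there are a closed Riemannian $\nu$-manifold $M$ and a smooth closed 2-form $B$ on $M$, whose lift to the universal cover $\mathcal X$ is exact and equal to $\mathrm dA$, with the following property. Let*
$$\mathcal E(t):=\min\sigma\big((\mathrm d+itA)^*(\mathrm d+itA)\big)\quad\text{in }L^2(\mathcal X).$$
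*There are an interval $I$ and numbers $\mathcal E_1<\mathcal E_2$ such that $\mathcal E\le\mathcal E_1$ on a dense subset of $I$, while $\mathcal E\ge\mathcal E_2$ on a subset of measure at least $|I|/2$. At the points of the second set the spectra are not outer continuous.*

**Theorem 1.3.** *There are a finitely presented group $\Lambda$, an element $h=h^*\in\mathbb Q\Lambda$, a vector potential $a$ with periodic field and numbers $d_*<d$ such that $E(t):=\max\sigma(H^{ta})$ is $2\pi$-periodic and:*

1. *$E(t)=d$ if $t/2\pi$ is rational;*
2. *$E(t)<d$ if $t/2\pi$ is irrational and not a Liouville number;*
3. *$E(t)\le d_*$ on a subset of $[0,2\pi]$ of measure at least $\pi$.*

*In particular, outer continuity fails outside a set of Hausdorff dimension zero.*

**Theorem 1.4.** *There are a finitely generated group $\Gamma$ and $h=h^*\in\mathbb Q\Gamma$ with the following property. A $2\pi$-periodic function $f:\mathbb R\to[0,1]$ can be written as*
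$$f(t)=\max\sigma(H^{a_0+ta_1}),\qquad t\in\mathbb R,$$
*for vector potentials $a_0,a_1$ with periodic fields, if and only if $f$ is lower semicontinuous.*

Some comments will place these statements.

- In Theorem 1.2 the geometry is bounded, the field is bounded with all its derivatives, and the dependence on $t$ is linear. The space is simply connected, so the spectrum depends only on the field. The jumps are not an Aharonov–Bohm effect.
- By Theorem 1.3, the reduced algebras $C^*_r(\Lambda,e^{itc})$ attached to a real cocycle $c$ need not form a continuous field. Statements of this kind (compare [Ha, Theorem 2.7]) thus require a hypothesis on the group. In the discontinuous fields of [KW] and [HLS], the coefficient algebra or the group varies. Here only a scalar cocycle does.
- On $\mathbb Z^2$ spectral edges are Lipschitz for constant fields [Be], and Lipschitz up to a logarithm for bounded fields [Ne2, CP]. Theorem 1.4 shows that in general no regularity beyond semicontinuity survives.
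- Our groups are necessarily non-exact. We do not characterize the groups for which continuity holds.

Several ingredients come from earlier work. Expanders were used to produce discontinuities in [HLS], and were embedded in groups by Gromov [Gro] and Osajda [Os]. Lamplighter groups turn percolation operators into convolutions [DS, LNW], and linear relations between lamps were exploited by Austin [Au]. The passage to manifolds follows Colin de Verdière [CdV].

At zero field our construction also yields a projection of irrational trace, which is incompatible with the Baum–Connes conjecture (Remark 4.5). As far as we recall, a counterexample of this type was announced in a 2026 preprint of OpenAI, which we could not consult. It may well combine expanders, small cancellation and linear codes as we do. We claim priority neither for that consequence nor for the zero-field mechanism.

Section 2 reduces Theorems 1.3 and 1.4 to a realization statement, Theorem 2.1. Section 3 contains the geometric result needed for it, and Section 4 proves it. Section 5 deduces Theorem 1.2.

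## 2. The abstract part of the proof

Fix $d=314$. By [LPS], with $p=313$, there are connected bipartite $d$-regular graphs of arbitrarily large girth with two further properties. The ratio of diameter to girth is bounded, and all adjacency eigenvalues other than $\pm d$ have modulus at most $2\sqrt d$. We select a recursive sequence $X_n$ of them, with vertex sets $V_n$ of cardinality $N_n$ and girths $g_n$, such that
$$g_1\ge24,\qquad g_{n+1}\ge g_n+12,\qquad N_{n+1}\ge(n+1)N_n .$$
In particular $N_n\ge10^{20}\,n!$.

A *1-form* on a graph is a real antisymmetric function on its oriented edges. For a 1-form $\alpha$ on $X_n$ put
$$[T_n^\alpha\psi](u):=\sum_{v\sim u}e^{i\alpha(u,v)}\psi(v),\qquad\lambda_n(\alpha):=\max\sigma(T_n^\alpha).$$
Then $\lambda_n(\alpha)\le d$, with equality exactly when all circulations of $\alpha$ lie in $2\pi\mathbb Z$. Moreover
$$|\lambda_n(\alpha)-\lambda_n(\alpha')|\le d\,\|\alpha-\alpha'\|_\infty.\tag{2.1}$$

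The next statement says that a single periodic operator reproduces all these finite matrices, with independently prescribed fluxes.

**Theorem 2.1.**

*(i) There are a finitely generated group $\Gamma$, an element $h=h^*\in\mathbb Q\Gamma$, and a linear map sending each sequence $(\alpha_n)$ of 1-forms on the $X_n$ to a vector potential $a$ with periodic field, such that*
$$\sigma(H^a)\setminus[-\tfrac d2,\tfrac d2]=\overline{\bigcup_n\sigma(T_n^{\alpha_n})}\setminus[-\tfrac d2,\tfrac d2].\tag{2.2}$$

*(ii) Let $(\alpha_n)$ be integer-valued and recursive. There are a finitely presented group $\Lambda$, an element $h=h^*\in\mathbb Q\Lambda$ with $h(1)=0$, and a vector potential $a$ with periodic field, such that $H^{ta}$ is $2\pi$-periodic in $t$ and (2.2) holds for $ta$ and $(t\alpha_n)$, for all $t\in\mathbb R$.*

To use it we need fluxes for which $\lambda_n$ has a narrow peak. Put $d_*:=(1-\frac1{2000})d$.

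**Lemma 2.2.** *For every $n$ and every integer $1\le L\le N_n$ there are 1-forms $\theta,m$ on $X_n$, with $m$ integer-valued and $\|m\|_\infty\le L$, such that $\lambda_n(s\theta+tm)<d_*$ on the set*
$$P_L:=\{(s,t)\in[0,1]\times[-\pi,\pi]:\ s=1\ \text{ or }\ |t|\ge2\pi/L\}.$$

*Proof.* Write $N=N_n$ and orient the $dN/2$ edges. Suppose first that the values $\alpha(e)$ are independent random variables with $|\mathbb E\,e^{i\alpha(e)}|\le1/2$. We claim that
$$\mathbb P\big(\lambda_n(\alpha)>0.999\,d\big)\le e^{-N}.\tag{2.3}$$

Let $\psi$ be a unit vector with $\langle\psi,T_n^\alpha\psi\rangle>0.999\,d$. Then $\langle|\psi|,T^0_n|\psi|\rangle>0.999\,d$. Since $d-2\sqrt d\ge d/2$, the component of $|\psi|$ orthogonal to the constants has squared norm below $0.002$. Hence $|\psi|$ is within $2\sqrt{0.001}$ of the constant $N^{-1/2}$.

Rounding the phases of $\psi$ gives a function $\xi$, with values in the 100th roots of unity, such that $\|\psi-N^{-1/2}\xi\|<0.095$. It follows that
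$$\sum_{e=(u,v)}\operatorname{Re}\big(e^{i\alpha(e)}\,\overline{\xi(u)}\,\xi(v)\big)>0.8\cdot\frac{dN}2 .$$
For fixed $\xi$ the mean of this sum is at most $0.5\cdot dN/2$. By Hoeffding's inequality the event has probability at most $\exp(-0.045\,dN/2)\le e^{-7N}$. There are $100^N$ choices of $\xi$, which proves (2.3).

Now take all $\theta(e)$ uniform in $[-\pi,\pi]$ and all $m(e)$ uniform in $\{1,\dots,L\}$, independently. We have $\mathbb E\,e^{i\theta(e)}=0$, and $|\mathbb E\,e^{itm(e)}|\le\pi/(L|t|)$ for $0<|t|\le\pi$. So (2.3) applies to $s\theta+tm$ at each point of $P_L$.

Choose at most $10^9L$ points of $P_L$ such that every point of $P_L$ differs from one of them by some $(\Delta s,\Delta t)$ with $\pi|\Delta s|+L|\Delta t|<1/2000$. Since $10^9Le^{-N}<1$, some pair $(\theta,m)$ gives $\lambda_n\le0.999\,d$ at all the chosen points. We conclude by (2.1). ∎

*Proof of Theorem 1.3.* Apply Lemma 2.2 with $L=2^{n+2}$ and keep only $s=0$. This gives integer forms $m_n$ with
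$$\lambda_n(tm_n)<d_*\quad\text{if }\operatorname{dist}(t/2\pi,\mathbb Z)\ge2^{-n-2}.$$
A strict inequality of this kind can be certified by a finite computation, thanks to (2.1). So the $m_n$ can be chosen recursively. Apply Theorem 2.1(ii) to $\alpha_n:=n\,m_n$. Then
$$\max\{E(t),d/2\}=\max\Big\{\sup_n\lambda_n(tn\,m_n),\,d/2\Big\}.$$

If $nt\in2\pi\mathbb Z$, the $n$-th term equals $d$. This proves 1.

The $n$-th term is below $d_*$ unless $\operatorname{dist}(nt/2\pi,\mathbb Z)<2^{-n-2}$. These exceptional sets have total measure at most $\pi$ in $[0,2\pi]$, which proves 3.

An irrational, non-Liouville $t/2\pi$ is exceptional for only finitely many $n$. Each $m_n$ has a nonzero integer circulation, because $\lambda_n(\pi m_n)<d$. Hence each of these finitely many terms is strictly below $d$, which proves 2. ∎

*Proof of Theorem 1.4.* Necessity was noted after Definition 1.1. Put $d_1:=(d+d_*)/2$. We shall realize every lower semicontinuous $2\pi$-periodic $f:\mathbb R\to[d_1,d]$ with the element $h$ of Theorem 2.1(i). The theorem then holds for $(h-d_1)/(d-d_1)$.

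Enumerate the pairs $(L,\tau)$, with $L\ge1$ and $\tau\in\{2\pi j/L^2:0\le j<L^2\}$, in order of nondecreasing $L$. The $n$-th pair has $L\le n\le N_n$. For this pair take $\theta,m$ on $X_n$ from Lemma 2.2, and let
$$y_n:=\min\{f(t):|t-\tau|\le4\pi/L\}.$$

The continuous function $s\mapsto\max_t\lambda_n(s\theta+tm)$ equals $d$ at $s=0$ and is below $d_*$ at $s=1$. Choose $s$ where it equals $y_n$, and a point $t_*\in[-\pi,\pi]$ where the maximum is attained. Since $y_n>d_*$, we have $|t_*|<2\pi/L$. Set
$$\alpha_n^0:=s\theta+(t_*-\tau)m,\qquad\alpha_n^1:=m,\qquad f_n(t):=\lambda_n(\alpha_n^0+t\alpha_n^1).$$

Then $f_n\le y_n=f_n(\tau)$, and $f_n(t)<d_*$ when $\operatorname{dist}(t-\tau,2\pi\mathbb Z)\ge4\pi/L$. Thus $f_n\le f$ everywhere.

Given $t$ and $L$, choose $\tau$ within $2\pi/L^2$ of $t$ modulo $2\pi$. By (2.1), the corresponding index satisfies $f_n(t)\ge y_n-2\pi d/L$. As $L\to\infty$ the right side tends to $f(t)$, by lower semicontinuity. Hence $\sup_nf_n=f$, and (2.2) finishes the proof. ∎

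## 3. An ordering result

Osajda's theorem [Os] applies to the sequence $(X_n)$. It provides a finite set $S$ and a labelling of the oriented edges by $S^\pm:=S\sqcup S^{-1}$, with inverse labels on opposite edges, such that:

- **(L1)** the edges leaving a vertex have different labels;
- **(L2)** if a non-backtracking path in $X_n$ has length at least $g_n/12$, no other path in $\bigsqcup_jX_j$ has the same label.

The labelling is obtained graph by graph through a finite search, so it can be taken recursive. This is also the form needed in [Os] for the application to closed manifolds.

Let $G$ be the group generated by $S$ whose relations are the labels of the closed paths of the $X_n$. Let $\mathcal G$ be its Cayley graph and $|v|$ the word length. The graph $\mathcal G$ is bipartite, since all relations have even length.

A *copy* is a label-preserving map $R:X_n\to\mathcal G$. We write $g(R):=g_n$ and $N(R):=N_n$. Every copy is an isometric embedding with convex image [GS, Lemma 2.15], and we use the same letter for the image. If two copies agree at one vertex of $X_n$, they are equal. So (L2) and convexity give
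$$\operatorname{diam}(R\cap R')<\tfrac1{12}\min\{g(R),g(R')\}\qquad\text{for }R\ne R'.\tag{3.1}$$

A *shell* is a subpath $u$ of a simple closed path $c'$ in a copy $R$ such that $|u|>|c'|-g(R)/4$. A shell is never geodesic. We need the following standard form of Greendlinger's lemma.

**Lemma 3.1.** *A simple closed path $c$ in $\mathcal G$ either lies in a copy or contains two shells without common edges.*

*Proof.* By the graphical van Kampen lemma [Gr, Lemma 2.13], $c$ bounds a diagram whose faces are labelled by simple closed paths of the $X_n$, and in which the label of each interior arc occurs at two different places of $\bigsqcup X_j$. By (L2), the interior arcs of a face coming from $X_n$ are shorter than $g_n/12$. The diagram is a disc because $c$ is simple.

If there is one face, $c$ lies in a copy. Otherwise Euler's formula gives
$$\sum_\Pi\big(6-2e(\Pi)-i(\Pi)\big)\ge6,$$
where $e$ and $i$ count the exterior and interior arcs of the face $\Pi$. Only faces with $e=1$ and $i\le3$ contribute positively, and each contributes at most $3$. So there are two such faces, and their exterior arcs are shells. ∎

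In particular $\mathcal G$ has no loops or multiple edges. Call $p\in R$ an *entrance* of $R$ if some geodesic from $1$ to $p$ meets $R$ only at $p$.

**Lemma 3.2.** *Two entrances of a copy $R$ are at distance less than $g(R)/12$.*

*Proof.* Let $p\ne p'$ be entrances, with geodesics $\gamma,\gamma'$ as in the definition, and let $o$ be the last common vertex of these. Let $\rho\subset R$ be a geodesic from $p$ to $p'$. The path $\rho$ and the parts of $\gamma,\gamma'$ after $o$ form a simple closed path.

If that path lies in a copy, the copy differs from $R$, and (3.1) applies. Otherwise it contains a shell $u\subset c'\subset R'$ of which $o$ is not an interior vertex. We have $R'\neq R$, since otherwise $u$ would be contained in the geodesic $\rho$.

If $u$ contains $\rho$, then (3.1) applies again. If not, $u$ consists of a subpath of one of $\gamma,\gamma'$ and a subpath of $\rho$, either of which may be trivial. Then $|u|<|c'|/2+g(R')/12$. This contradicts $|u|>|c'|-g(R')/4$, because $|c'|\ge g(R')$. ∎

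Define the *level* and the *core* of a copy by
$$\ell(R):=\operatorname{dist}(1,R)+g(R)/4,\qquad R^+:=\{v\in R:|v|>\ell(R)\}.$$
Only finitely many copies have level below a given bound. We fix an enumeration of all copies in order of nondecreasing level.

**Proposition 3.3.**

1. *The cores are pairwise disjoint.*
2. *$R\setminus R^+$ lies in a ball of $R$ of radius $g(R)/3$. Such a ball spans a tree and has at most $N(R)/200$ vertices.*
3. *Each copy $R$ meets the preceding copies only in $R\setminus R^+$.*
4. *If a vertex $v$ has at least two neighbours of length $|v|-1$, then $v$ and all these neighbours lie in one core.*

*Proof.* Let $g=g(R)$, and let $p$ be a point of $R$ closest to $1$; it is an entrance. A geodesic from $1$ to $v\in R$ first meets $R$ at an entrance $p'$, and then stays in $R$ by convexity. Lemma 3.2 gives $|p|\le|p'|<|p|+g/12$.

If $v\in R^+$, this geodesic therefore ends with more than $g/6$ edges in $R$. Together with (3.1), this proves 1.

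If $v\notin R^+$, then $\operatorname{dist}(p,v)<g/12+g/4=g/3$. A ball of this radius spans a tree, and the ball of radius one larger has at least $d-1$ times as many vertices. This proves 2.

A vertex of $R^+$ lying in a copy $R'$ with $\ell(R')\le\ell(R)$ also lies in the core of $R'$. So 3 follows from 1.

For 4, take two such neighbours $v_1,v_2$ and geodesics from $1$ to $v$ through them. From their last common vertex $o$ before $v$, these geodesics form a simple closed path. If it lies in a copy $R$, then $|v|-|o|\ge g(R)/2$. Otherwise it contains a shell, in some copy $R$, of which $o$ is not an interior vertex. The shell is not geodesic, so $v$ is an interior vertex of it, and one of its two halves is longer than $3g(R)/8$.

In both cases $v,v_1,v_2\in R$ and
$$|v|-\operatorname{dist}(1,R)>\tfrac38g(R)\ge\tfrac14g(R)+1.$$
Thus $v,v_1,v_2\in R^+$. By 1, the copy $R$ does not depend on the pair $v_1,v_2$. ∎

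## 4. A crossed product with prescribed spectrum

We now prove Theorem 2.1. The ordering will be used twice, first to prescribe fluxes and then to prescribe lamp configurations.

**Lemma 4.1.** *To each sequence $(\alpha_n)$ one can assign, linearly, a 1-form $\alpha$ on $\mathcal G$ whose pull-back by any copy of $X_n$ differs from $\alpha_n$ by a gradient. It is integer-valued if all $\alpha_n$ are. Its circulation along a closed path depends only on the label of the path.*

*Proof.* Proceed along the enumeration of copies. When a copy $R$ of $X_n$ is reached, the edges of $R$ on which $\alpha$ is already defined form a forest, by Proposition 3.3. Count the other vertices of $R$ as trivial trees. There is a unique function $\varphi$ on $R$, vanishing at a fixed root of each tree, such that $\alpha=\alpha_n+\mathrm d\varphi$ on the forest. Use this formula to define $\alpha$ on all of $R$. On edges lying in no copy put $\alpha=0$.

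The label of a closed path in $\mathcal G$ is freely equal to a product of conjugates of labels of closed paths in the $X_n$. The circulation of $\alpha$ is then the sum of the corresponding circulations of the $\alpha_n$, whatever the starting point. ∎

For each $k\in G$ fix a word representing it, using the word $s$ for $s\in S^\pm$. Let $a'(x,y)$ be the integral of $\alpha$ along the path from $x$ labelled by the word chosen for $x^{-1}y$. Put
$$a(x,y):=\tfrac12\big(a'(x,y)-a'(y,x)\big).\tag{4.1}$$
By Lemma 4.1 this is a vector potential on $G$ with periodic field. It agrees with $\alpha$ on edges.

Next we construct the lamps. A *star* is a $d$-element subset of $S^\pm$; let $D_0$ be the number of stars. Choose a multiple $K\ge100$ of $20$ with $2^{K/20}\ge8D_0$. Identify the stars with distinct nonzero elements of $\mathbb A:=\mathbb F_2^K$. By (L1), the labels leaving a vertex of $X_n$ form a star. This defines a word $w_n\in\mathbb A^{V_n}$.

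**Lemma 4.2.** *There is a linear subspace $C_n\subset\mathbb A^{V_n}$ containing $w_n$ such that:*

1. *every word of $C_n$ other than $w_n$ has stars at no more than $N_n/10$ vertices;*
2. *the restriction map $C_n\to\mathbb A^F$ is onto whenever $|F|\le N_n/100$.*

*Proof.* Write $N=N_n$. Let $C_n$ be spanned by $w_n$ and $k=KN/20$ independent uniformly random words. A combination involving at least one random word is uniformly distributed, and the zero word has no stars. So 1 fails with probability at most
$$2^{k+1}\,2^N\,(D_02^{-K})^{N/10}\le2\cdot4^{-N}.$$

If 2 fails, some nonzero linear form depending on at most $N/100$ vertices annihilates all the random words. This has probability at most $2^N2^{KN/100}2^{-k}\le8^{-N}$. The two probabilities add up to less than one. ∎

The $C_n$ can be found by finite search. Define the compact abelian group
$$\Omega:=\{\omega\in\mathbb A^G:\ \omega\circ R\in C_n\text{ for every }n\text{ and every copy }R\text{ of }X_n\}.$$
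It is invariant under translations by $G$.

**Lemma 4.3.** *For every copy $R_0$ of $X_n$, the map $\Omega\ni\omega\mapsto\omega\circ R_0\in C_n$ is onto.*

*Proof.* Prescribe any word of $C_n$ on $R_0$, and run through the other copies in order. When $R$ is reached, its vertices already carrying a value lie in $(R\setminus R^+)\cup(R\cap R_0)$. By Proposition 3.3 and (3.1), there are at most $N(R)/100$ of them. By Lemma 4.2 their values extend to a word of the required subspace on $R$. Every vertex lies in some copy, so this defines an element of $\Omega$. ∎

For $\omega\in\Omega$ let $Y_\omega\subset\mathcal G$ be the following graph. The edge from $x$ to $xs$ belongs to it when $\omega(x)$ is a star containing $s$ and $\omega(xs)$ is a star containing $s^{-1}$. All degrees in $Y_\omega$ are at most $d$. Let $H_\omega^a$ be the operator on $\ell^2(G)$ with entries $e^{ia(x,y)}$ on the edges of $Y_\omega$ and zero elsewhere.

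Call a copy $R$ of $X_n$ *perfect* if $\omega\circ R=w_n$. A perfect copy is a connected component of $Y_\omega$. By Lemma 4.1, the restriction of $H^a_\omega$ to it is gauge equivalent to $T_n^{\alpha_n}$.

**Proposition 4.4.** *On the complement $W$ of the union of the perfect copies, $H_\omega^a$ has norm at most $d/2$.*

*Proof.* It suffices to bound the adjacency operator of $Y_\omega$ on $W$. We split the edges into two classes.

The first class consists of the edges with both ends in one core $R^+$. Such an edge lies in $R$, and $R$ is not perfect. Its ends lie in the set $F$ of vertices of $R$ carrying stars, and $|F|\le N(R)/10$ by Lemma 4.2. For a nonnegative unit vector $u$ supported in $F$, the eigenvalue bound for $X_n$ gives
$$\langle u,T_n^0u\rangle\le d\,|F|/N_n+2\sqrt d\le d/10+2\sqrt d .$$
The cores are disjoint, so this bounds the norm of the whole first class.

Orient each remaining edge towards its end of smaller word length. By Proposition 3.3(4), at most one of these edges leaves each vertex, and at most $d$ arrive. The adjacency operator of this class is therefore $J+J^*$ with $\|J\|\le\sqrt d$.

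The total is at most $d/10+4\sqrt d<d/2$. ∎

*Proof of Theorem 2.1(i).* The dual group $\widehat\Omega$ is a quotient of $\bigoplus_G\widehat{\mathbb A}$. Hence
$$\Gamma:=\widehat\Omega\rtimes G$$
is finitely generated. For $s\in S^\pm$ let $p_s$ be the indicator function of the set of $\omega$ for which $\omega(1)$ is a star containing $s$. It is a rational combination of characters, so $p_s\in\mathbb Q\widehat\Omega$. Put
$$h:=\sum_{s\in S^\pm}p_s\,s\,p_{s^{-1}}=h^*\in\mathbb Q\Gamma,\tag{4.2}$$
and pull back the potential (4.1) by the projection $\Gamma\to G$.

Write the elements of $\Gamma$ as $\chi x$, with $\chi\in\widehat\Omega$ and $x\in G$. The Fourier transform in $\chi$ identifies $\ell^2(\Gamma)$ with $L^2(\Omega;\ell^2(G))$. Right convolution by $p_s$ becomes multiplication by the indicator of "$\omega(x)$ is a star containing $s$". Right translation by $s$ acts only on $x$. Therefore
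$$H^a\cong\int_\Omega^\oplus H^a_\omega\,\mathrm d\omega .$$

Proposition 4.4 gives the inclusion $\subset$ in (2.2). By Lemma 4.3, a given copy of $X_n$ is perfect on a set of Haar measure $1/|C_n|>0$. Hence every eigenvalue of $T_n^{\alpha_n}$ is an eigenvalue of $H^a$, which gives the other inclusion. ∎

*Proof of Theorem 2.1(ii).* Let $\widetilde G$ be generated by $S$ and a central element $z$, with the relations $\operatorname{label}(c)=z^{\alpha_n(c)}$. Here $c$ runs over the closed paths of the $X_n$, and $\alpha_n(c)$ is the circulation. By Lemma 4.1, the formulas
$$(x,j)\,s:=(xs,\ j+\alpha(x,xs)),\qquad(x,j)\,z:=(x,\ j+1)$$
define a right action of $\widetilde G$ on $G\times\mathbb Z$. So $z$ has infinite order. As $\widetilde G/\langle z\rangle=G$, the action is simply transitive.

Let $\widetilde\Gamma:=\widehat\Omega\rtimes\widetilde G$, where $\widetilde G$ acts through $G$. The kernel of $\bigoplus_G\widehat{\mathbb A}\to\widehat\Omega$ is generated by the translates of the annihilators of the $C_n$. Thus $\widetilde\Gamma$ is finitely generated and recursively presented. By Ould Houcine's version of Higman's theorem [OH], every such group embeds in a finitely presented group with the same centre. Let $\widetilde\Lambda\supset\widetilde\Gamma$ be such a group. Then $\Lambda:=\widetilde\Lambda/\langle z\rangle$ is finitely presented.

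Define $\widetilde h\in\mathbb Q\widetilde\Gamma$ by formula (4.2). Let it act by $\psi\mapsto\sum_k\widetilde h(k)\psi(\cdot\,k)$ on the functions that satisfy $\psi(xz)=e^{it}\psi(x)$ and are square summable modulo $\langle z\rangle$. For functions on $\widetilde\Gamma$, the identification $\widetilde G\cong G\times\mathbb Z$ shows that this is the operator of part (i) for the sequence $(t\alpha_n)$. For functions on $\widetilde\Lambda$ it is a direct sum of copies of that operator, one for each left coset of $\widetilde\Gamma$.

It remains to write the latter operator in the form (1.1). The support of $\widetilde h$ is symmetric and lies in $\bigcup_s\widehat\Omega s$, so it projects injectively into $\Lambda\setminus\{1\}$. Let $h$ be the image of $\widetilde h$. Choose a section $\varsigma:\Lambda\to\widetilde\Lambda$ mapping the support of $h$ onto that of $\widetilde h$, and define integers $a'(x,y)$ by
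$$\varsigma(x)\,\varsigma(x^{-1}y)=\varsigma(y)\,z^{a'(x,y)}.$$
The sum of $a'$ around a triangle is translation invariant, and $a'(y,x)=-a'(x,y)$ when $h(x^{-1}y)\ne0$. So (4.1) defines a vector potential on $\Lambda$ with periodic field, integer-valued on these pairs. Through $\psi\mapsto\psi\circ\varsigma$, our operator becomes $H^{ta}$. ∎

**Remark 4.5.** At zero field $d$ is an isolated eigenvalue, so its spectral projection lies in $C_r^*(\Gamma)$. The identity belongs to $N_n$ copies of $X_n$. Each is perfect with probability $1/|C_n|$, and then contributes $1/N_n$ to the diagonal entry. The trace of the projection is therefore $\sum_n2^{-\dim C_n}$. This is irrational, since $\dim C_n$ is comparable to $N_n$ and $N_{n+1}/N_n\to\infty$. By [Lu], classes in the range of the Baum–Connes map have rational trace. This is the consequence mentioned in the Introduction; we do not use it.

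## 5. A passage to manifolds

We prove Theorem 1.2, starting from the objects $\Lambda,h,a,E$ constructed for Theorem 1.3. Put $\delta:=d-d_*$.

Let $k_1,\dots,k_J$ be the support of $h$. Write $h(k_j)=2\mu_je^{i\vartheta_j}$ with $\mu_j>0$ and $\vartheta_j\in\{0,\pi\}$, and put $C_h:=2\sum_j\mu_j$. For a large number $P$ set $\gamma_j(x):=Pa(x,xk_j)+\vartheta_j$ and
$$Q_t(\phi):=\sum_{x\in\Lambda}\sum_j\mu_j\big|\phi(x)-e^{it\gamma_j(x)}\phi(xk_j)\big|^2,\qquad e(t):=\inf_{\|\phi\|=1}Q_t(\phi).$$
Expanding the squares gives
$$|e(t)-C_h+E(Pt)|\le\pi C_h|t-1|.$$
Fix $P$ so that the right side is at most $\delta/10$ on $I:=[1,1+2\pi/P]$. By Theorem 1.3,
$$\begin{aligned}e&\le C_h-d+\tfrac1{10}\delta&&\text{on a dense subset of }I,\\ e&\ge C_h-d+\tfrac9{10}\delta&&\text{on a subset of measure at least }|I|/2.\end{aligned}\tag{5.1}$$

Since $\nu\ge4$ and $\Lambda$ is finitely presented, there is a closed $\nu$-manifold $M$ with fundamental group $\Lambda$. Choose a closed ball $D\subset M$ and disjoint tubes $\Theta_j\cong[0,1]\times\mathbb B^{\nu-1}$, attached to $D$ along their two ends and representing the $k_j$. Choose a metric $\mathsf g_0$ in which $D$ has volume $1$ and $\Theta_j$ is a product of length $1$ with cross-section of volume $\mu_j$.

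On the universal cover $\mathcal X$, denote the lifts of $D$ by $xD$. A lift of $\Theta_j$ runs from $xD$ to $xk_jD$. Let $r\in[0,1]$ be its axial coordinate, and let $\beta(r)$ be smooth, equal to $0$ near $0$ and to $1$ near $1$.

Take a smooth partition of unity $(\chi_x)_{x\in\Lambda}$ on $\mathcal X$, formed by the translates of one compactly supported function. We require that $\chi_x=1$ on $xD$, and that $\chi_x=1-\beta$ and $\chi_{xk_j}=\beta$ on the tube from $xD$ to $xk_jD$. Let $A_0$ be the lift of a smooth 1-form on $M$ that vanishes on $D$ and equals $\vartheta_j\,\mathrm d\beta$ on $\Theta_j$. Define
$$A:=A_0+P\sum_{x,y}a(x,y)\,\chi_x\,\mathrm d\chi_y .$$
Then $A=0$ on the balls and $A=\gamma_j(x)\,\mathrm d\beta$ on the tubes. Since $\sum\chi_w=1$ and $\sum\mathrm d\chi_w=0$,
$$\mathrm dA=\mathrm dA_0+P\sum_{w,x,y}b(w,x,y)\,\chi_w\,\mathrm d\chi_x\wedge\mathrm d\chi_y .$$
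This form is $\Lambda$-invariant, so it is the lift of a closed 2-form $B$ on $M$.

For small $\eta>0$, let $\rho_0$ equal $1$ on $D$, $\eta$ on the rest of the tubes, and $\eta^2$ elsewhere. Choose a smooth $\rho$ with $\rho_0\le\rho\le1$ that equals $\rho_0$ outside a set $Z\subset M$ of volume at most $\eta^\nu$. Let $\mathcal E_\eta(t)$ be the bottom of the spectrum for the metric $\rho^{2/(\nu-2)}\mathsf g_0$. It is the infimum of $q(u)/\mathsf m(u)$, where
$$q(u):=\int_{\mathcal X}|(\mathrm d+itA)u|^2\rho,\qquad\mathsf m(u):=\int_{\mathcal X}|u|^2\rho^{\nu/(\nu-2)},$$
and all norms and volumes refer to $\mathsf g_0$.

**Proposition 5.1.** *As $\eta\to0$, $\mathcal E_\eta(t)/\eta\to e(t)$ uniformly for $t\in I$.*

*Proof.* Constants $C$ are independent of $\eta$ and of $t\in I$.

*Upper bound.* Choose a compactly supported Lipschitz function $u_1$ on $\mathcal X$, with support and Lipschitz norm bounded uniformly in $t$, such that:

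- $u_1=1$ on $D$;
- $u_1=(1-r)e^{-it\gamma_j(1)\beta}$ on the tube from $D$ to $k_jD$;
- $u_1=r\,e^{it\gamma_j(k_j^{-1})(1-\beta)}$ on the tube from $k_j^{-1}D$ to $D$;
- $u_1=0$ on all other balls and tubes.

As $\mathcal X$ is simply connected, $x^*A-A=\mathrm df_x$ with $f_x=0$ on $D$. Define the magnetic translates $u_x$ by $x^*u_x=e^{-itf_x}u_1$. Then $|(\mathrm d+itA)u_x|$ is a translate of $|(\mathrm d+itA)u_1|$.

For finitely supported $\phi$ let $u:=\sum_x\phi(x)u_x$. It equals $\phi(x)$ on $xD$, so $\mathsf m(u)\ge\|\phi\|^2$. On the tube from $xD$ to $xk_jD$,
$$u=e^{-it\gamma_j(x)\beta}\big[(1-r)\phi(x)+r\,e^{it\gamma_j(x)}\phi(xk_j)\big].$$
Hence $q(u)\le\eta\,Q_t(\phi)+C(\eta^2+\eta^\nu)\|\phi\|^2$, and
$$\mathcal E_\eta(t)\le\eta\,e(t)+C\eta^2.$$

*Lower bound.* By the upper bound it suffices to consider $u\in C_c^\infty(\mathcal X)$ with $\mathsf m(u)=1$ and $q(u)\le C\eta$. The diamagnetic inequality and $\rho\ge\eta^2$ give $\int|\mathrm d|u||^2\le C/\eta$.

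Let $U\supset D$ be a smooth bounded connected domain whose translates cover $\mathcal X$. The Sobolev–Poincaré inequality on these translates gives
$$\sum_x\|u\|^2_{L^{2\nu/(\nu-2)}(xU)}\le C\int_{\mathcal X}|\mathrm d|u||^2+C\sum_x\int_{xD}|u|^2\le C/\eta .$$
By Hölder's inequality, the lift of $Z$ contributes at most $C\eta$ to $\mathsf m(u)$. Outside this lift and the balls we have $\rho\le\eta$, so that region contributes at most $C\eta^{2/(\nu-2)}$. Thus the balls carry mass $1-o(1)$.

Let $\phi(x)$ be the mean of $u$ over $xD$. On the balls $A=0$ and $\rho=1$, so the Poincaré and trace inequalities give
$$\sum_x\Big(\|u-\phi(x)\|^2_{L^2(xD)}+\|u-\phi(x)\|^2_{L^2(\partial(xD))}\Big)\le C\,q(u)\le C\eta .\tag{5.2}$$
In particular $\|\phi\|^2=1-o(1)$.

On each axial segment of the tube from $xD$ to $xk_jD$,
$$\big|u(0,\cdot)-e^{it\gamma_j(x)}u(1,\cdot)\big|^2\le\int_0^1|(\mathrm d+itA)u|^2\,\mathrm dr .$$
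Integrate over the cross-sections, sum over the tubes, and use $\rho\ge\eta$ together with (5.2). This yields
$$Q_t(\phi)^{1/2}\le\big(q(u)/\eta\big)^{1/2}+C\eta^{1/2}.$$
Therefore $q(u)/\eta\ge e(t)-o(1)$, uniformly in $t$. ∎

Fix $\eta$ so that $|\mathcal E_\eta/\eta-e|\le\delta/10$ on $I$. By (5.1), Theorem 1.2 holds with
$$\mathcal E_1=\eta\big(C_h-d+\tfrac15\delta\big),\qquad\mathcal E_2=\eta\big(C_h-d+\tfrac45\delta\big).$$
At each $t\in I$ with $\mathcal E(t)\ge\mathcal E_2$, the compact set $[0,\mathcal E_1]$ violates outer continuity. ∎
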